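\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\mumin}{\mu_{\min}}
\newcommand{\mumax}{\mu_{\max}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\charac}{char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\title{A sharp slope criterion for Tschirnhausen bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deopurkar and Patel proved that a sufficiently positive twist of any vector bundle on a curve is the Tschirnhausen bundle of a smooth cover. We bound the twist. An ample bundle of rank $d-1$ on a curve of genus $g$ is Tschirnhausen as soon as $2\mumin-\mumax\geq 100dg$, in every characteristic. The coefficient $2$ is optimal on every curve, the bound is exactly sharp on $\P^1$, and the term $100dg$ has the optimal order for $g\geq 2$. In characteristic zero, we also extend their theorem to bases of any dimension, using covers with rational singularities.
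\end{abstract}
\maketitle

\section{Introduction}

A finite flat morphism $\phi\colon X\to Y$ of degree $d$ determines a vector bundle $E_\phi=(\phi_*\O_X/\O_Y)^\vee$ of rank $d-1$, its \emph{Tschirnhausen bundle}. Let $Y$ be a smooth projective curve and $E$ a bundle of rank $d-1$ on it. In characteristic zero or greater than $d$, Deopurkar and Patel showed that there is an integer $n$ such that $E\otimes L$ is the Tschirnhausen bundle of a smooth cover whenever $\deg L\geq n$ \cite[Theorem~1.1]{DP}. Their theorem gives no value for $n$. How large does it have to be?

We answer this in terms of the largest and smallest Harder--Narasimhan slopes $\mumax(E)$ and $\mumin(E)$. Let $k$ be an algebraically closed field of any characteristic, and let $d\geq 3$.

\begin{theorem}[Main]\label{thm:main}
Let $Y$ be a smooth connected projective curve of genus $g$ over $k$. Let $E$ be a vector bundle of rank $d-1$ on $Y$ with $\mumin(E)>0$ and
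\begin{equation}\label{eq:main}
2\mumin(E)-\mumax(E)\geq 100\,dg .
\end{equation}
Then there are a smooth connected curve $X$ and a finite separable map $\phi\colon X\to Y$ of degree $d$ with $\phi_*\O_X\cong\O_Y\oplus E^\vee$. If $\charac k=0$, then $\phi$ can be chosen to have monodromy group $S_d$.
\end{theorem}

Thus, for an arbitrary $E$, the theorem of Deopurkar and Patel holds for any integer $n>-\mumin(E)$ with
\[ n\geq \mumax(E)-2\mumin(E)+100\,dg. \]

Both sides of \eqref{eq:main} are forced (Proposition~\ref{prop:sharp}). For every $Y$ and $d$, there are bundles with arbitrarily large $\mumin$ and with $2\mumin-\mumax=-1$ that come from no smooth connected cover. So the coefficient $2$ cannot be increased, and for $g=0$ the right side cannot be lowered to $-1$. For $g\geq 2$, the right side has to be at least about $(d-1)(g-1)/2$, even for stable bundles. We have not tried to optimize the constant $100$, and we do not know whether the factor $d$ is needed when $g=1$. Condition \eqref{eq:main} is not necessary for an individual bundle to be Tschirnhausen.

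Over a base of large dimension, the covers with a given Tschirnhausen bundle may all fail to be smooth, or even Gorenstein \cite[Example~4.2]{DP}. Our second result says that rational singularities always suffice.

\begin{theorem}\label{thm:higher}
Suppose $\charac k=0$. Let $Y$ be a smooth connected projective variety of positive dimension, $E$ a vector bundle of rank $d-1$, and $L$ an ample line bundle. For all large $m$, there are an irreducible variety $X$ with rational singularities and a finite flat map $\phi\colon X\to Y$ with $\phi_*\O_X\cong \O_Y\oplus(E\otimes L^m)^\vee$.
\end{theorem}

Resolving the singularities of $X$ gives a generically finite map from a smooth variety with the same direct image, and with no higher direct images. This answers the question on generically finite maps in \cite[\S4.1]{DP}, and gives an answer to the question on singularities posed there.

\subsection{Motivation and related work}

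\subsubsection{Scrollar invariants}
For $Y=\P^1$ we have $E_\phi=\O(e_1)\oplus\dots\oplus\O(e_{d-1})$, and the integers $e_1\leq\dots\leq e_{d-1}$ are the scrollar invariants of $\phi$. Here Theorem~\ref{thm:main} reads as follows.

\begin{corollary}\label{cor:P1}
Any positive integers $e_1\leq\dots\leq e_{d-1}$ with $e_{d-1}\leq 2e_1$ are the scrollar invariants of a smooth connected cover of $\P^1$. In characteristic zero, the cover can be chosen to have monodromy group $S_d$.
\end{corollary}

Ballico \cite{Bal} and Coppens \cite{Cop} realized all tuples with a given spread $e_{d-1}-e_1$ in large genus, using nodal curves on $\P^1\times\P^1$. The best bound of this kind known to us is due to Redigolo \cite{Red}. In characteristic zero, he realizes all tuples for which the genus of the cover exceeds $6(d-1)(e_{d-1}-e_1)$. This hypothesis implies $e_{d-1}<\frac65e_1$.

Vakil and Vemulapalli \cite{VV} proved that covers with no intermediate subcover satisfy $e_{i+j}\leq e_i+e_j$, and the converse is Conjecture~1.3 of their paper. They realized the tuples that can be ordered so that $(0,e_1,\dots,e_{d-1},0)$ is concave. Neither their region nor ours contains the other; for instance, a concave sequence takes each non-maximal value at most twice. Corollary~\ref{cor:P1} proves the conjectured existence in all degrees throughout the region $e_{d-1}\leq 2e_1$. For the classification in degrees five and six, see the work of Frengley and Vemulapalli \cite{FV5,FV6}.

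\subsubsection{Maroni loci}
When $g>0$, Coskun, Larson, and Vogt \cite{CLV} established the semistability of the Tschirnhausen bundle of a general primitive cover. We know of no earlier explicit bound on the twist that applies to all bundles on such a curve.

The covers built in \cite{DP} lie on components of the Maroni locus $\{\phi : E_\phi\cong E\}$ of the expected codimension $h^1(\End E)$ in the Hurwitz space. No construction with this property can prove Theorem~\ref{thm:main}. Indeed, for $E=\O(a)^{m}\oplus\O(2a)^{m}$ on $\P^1$, the expected codimension is $m^2(a-1)$, whereas the Hurwitz space has dimension only $6ma$.

\subsection{Strategy of proof}
We obtain $X$ by normalizing a nodal curve in $Y\times\P^1$. Ballico and Coppens place the nodes on $d-1$ horizontal lines, which produces split bundles. We replace the lines by a spectral curve of $E$, in the sense of Beauville, Narasimhan, and Ramanan \cite{BNR}.
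\begin{enumerate}
\item We write $E$ as the direct image of a line bundle on a curve $\Gamma\subset Y\times\P^1$. It then suffices to find a curve whose nodes lie on $\Gamma$ and form a divisor in a prescribed class.
\item A node at a given point imposes three conditions, which is too many for the sharp bound. A node that may slide along $\Gamma$ imposes only two. Over a rational curve $R$, we write down a curve with as many nodes as possible on $d-1$ lines, for which these pairs of conditions are independent.
\item Over $Y$, we construct a curve of degree $O(dg)$ in the $Y$-direction whose nodes correct the divisor class on $\Gamma$.
\item We degenerate $Y$ to $Y\cup R$, glue the two curves, and deform. We keep the nodes that we want on $\Gamma$ and smooth the others. This step combines Severi's independent smoothing of nodes with a gluing in the style of Viro and Shustin \cite{Shu}.
\end{enumerate}
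Theorem~\ref{thm:higher} is proved independently in Section~\ref{sec:higher}.

\subsection{Conventions}
Projective bundles parametrize one-dimensional quotients. A singular point of a curve $\{f=0\}$ on a smooth surface is a node if and only if the Hessian matrix of $f$ is invertible there; this is true also in characteristic $2$. We often use that a bundle with $\mumin>2g-2$ has no $H^1$.

In Sections~\ref{sec:spectral} and~\ref{sec:proof}, $Y$ is a curve of genus $g$ with a fixed point $y_0$, and $\pi\colon S=Y\times\P^1\to Y$ is the projection. We set
\[
r=d-1,\qquad \delta=\begin{cases}2g+1&\text{if } g\geq1,\\ 0&\text{if } g=0,\end{cases}\qquad c=2\delta r .
\]

\section{Nodal models and spectral curves}\label{sec:spectral}

\subsection{The Tschirnhausen bundle of a normalization}
When $Y=\P^1$ and $\Gamma$ is a union of lines, the following is the computation of \cite{Cop}.

\begin{proposition}\label{prop:nodal}
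Let $L$ be a line bundle on $Y$. Let $X'\in|L\boxtimes\O(d)|$ be a nodal curve, finite over $Y$, with set of nodes $Z$, and let $\phi\colon X\to Y$ be its normalization. Suppose $Z$ lies in the smooth locus of a curve $\Gamma\subset S$ that is finite of degree $r$ over $Y$. Then
\[ E_\phi\cong \pi_*\big((L\boxtimes\O(r-1))|_\Gamma\otimes\O_\Gamma(-Z)\big). \]
\end{proposition}
\begin{proof}
Let $\nu\colon X\to X'$ be the normalization map. We have $\omega_{S/Y}(X')=L\boxtimes\O(r-1)$, and adjunction gives
\[ 0\to\omega_{S/Y}\to I_Z\otimes(L\boxtimes\O(r-1))\to\nu_*\omega_{X/Y}\to0 .\]
Push this forward to $Y$. We have $\pi_*\omega_{S/Y}=0$. The connecting map $\phi_*\omega_{X/Y}\to R^1\pi_*\omega_{S/Y}=\O_Y$ is the trace, which is dual to $\O_Y\to\phi_*\O_X$ and so has kernel $E_\phi$. Hence $E_\phi\cong\pi_*(I_Z\otimes(L\boxtimes\O(r-1)))$.

Now twist $0\to\O_S(-\Gamma)\to I_Z\to\O_\Gamma(-Z)\to0$ by $L\boxtimes\O(r-1)$. The first term then has degree $-1$ on the fibers of $\pi$, so all its direct images vanish.
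\end{proof}

\subsection{Spectral curves adapted to the slopes}
Fix a line bundle $D$ of degree $\delta$ on $Y$ and set $H=D\boxtimes\O(1)$. Then $H^2=2\delta$ and $H\cdot K_S=2g-2-2\delta$.

\begin{proposition}\label{prop:spectral}
Let $E$ be a bundle of rank $r$ on $Y$. There are a reduced curve $\Gamma\in|rH|$, finite over $Y$, with irreducible components $\Gamma_s\in|r_sH|$, and a line bundle $Q$ on $\Gamma$, with the following properties.
\begin{enumerate}
\item $\pi_*Q\cong E$.
\item $\deg Q|_{\Gamma_s}=r_s(\nu_s+\delta(r-1))$, where $\mumin(E)-\delta r\leq\nu_s\leq\mumax(E)+\delta r$.
\item The fiber of $\Gamma$ over $y_0$ consists of $r$ distinct points $(y_0,x_i)$, and the set $\{x_1,\dots,x_r\}$ may be taken to be general.
\end{enumerate}
\end{proposition}
\begin{proof}
If $g=0$, write $E=\bigoplus\O(e_i)$, and take $\Gamma_i=Y\times\{x_i\}$ and $Q|_{\Gamma_i}=\O(e_i)$.

Suppose $g\geq1$. Let $0=E_0\subset E_1\subset\dots\subset E$ be the Harder--Narasimhan filtration, and let $G_s=E_s/E_{s-1}$ have rank $r_s$ and slope $\mu_s$. Let $\mathcal P\subset\End E$ be the bundle of endomorphisms that preserve the filtration. It is an iterated extension of the bundles $G_t^\vee\otimes G_s$ with $s\leq t$. For every $y\in Y$, semistability gives
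\[ H^1(G_t^\vee\otimes G_s\otimes D(-2y))^\vee=\Hom(G_s\otimes D(-2y),G_t\otimes\omega_Y)=0 .\]
Therefore the global sections of $\pi^*\mathcal P\otimes H$ span the $1$-jets at every point of $S$. Take a general section
\[ \theta\colon\pi^*E\otimes H^{-1}\to\pi^*E, \]
with diagonal blocks $\theta_s$. Set $\Gamma_s=\{\det\theta_s=0\}$, $\Gamma=\sum\Gamma_s$, and $Q=\coker\theta$.

By a dimension count, $\theta_s$ misses the matrices of corank at least two and is transverse to those of corank one. So $\Gamma_s$ is smooth. It is ample, hence irreducible, and therefore finite over $Y$. Over $y_0$, the section $\theta$ is a general pencil of block triangular matrices. This gives (3) and shows that $\Gamma$ is reduced.

Block triangular matrices of corank at least two have codimension at least three. Indeed, such a matrix has a diagonal block of corank at least two, or it has two singular diagonal blocks. The first condition has codimension four. The second, for two given blocks, defines an irreducible set of codimension two whose general member has corank one. Thus $\theta$ has corank at most one on the surface $S$, and $Q$ is a line bundle on $\Gamma$. Since $H^{-1}$ has degree $-1$ on fibers, we get (1).

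Likewise, $Q_s=\coker\theta_s$ is a line bundle on $\Gamma_s$ with $\pi_*Q_s=G_s$. As $\chi(\O_{\Gamma_s})=r_s(1-g)-\delta r_s(r_s-1)$, we have
\[\deg Q_s=r_s\mu_s+\delta r_s(r_s-1).\]
The cokernel of $\theta$ on $E/E_{s-1}$ is a quotient of $Q$ and a line bundle on $\sum_{t\geq s}\Gamma_t$, so it is the restriction of $Q$ to that curve. The snake lemma now gives $Q_s\cong Q(-\sum_{t>s}\Gamma_t)|_{\Gamma_s}$. Since $\Gamma_s\cdot\Gamma_t=2\delta r_sr_t$, assertion (2) follows with
\[ \nu_s=\mu_s+\delta\Big(\sum_{t>s}r_t-\sum_{t<s}r_t\Big).\qedhere\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{A curve with many nodes over a rational base}
Let $R=\P^1$, and write $(t,x)$ for affine coordinates on $R\times\P^1$ near a given point.

\begin{proposition}[Key]\label{prop:tail}
Let $x_1,\dots,x_r\in\P^1$ be distinct and let $a\geq1$. There is a form $f=f_R$ of bidegree $(2a,d)$ on $R\times\P^1$ whose zero locus $X_R$ has the following properties.
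\begin{enumerate}
\item $X_R$ is finite and generically \'etale over $R$.
\item Its singular locus $\Sigma$ consists of $ra$ nodes, with $a$ of them on each line $R\times\{x_i\}$.
\item On forms $h$ of bidegree $(2a,d)$, the $2ra$ functionals
\[ h\mapsto h(p),\qquad h\mapsto (f_{tt}h_x-f_{xt}h_t)(p)\qquad(p\in\Sigma)\]
are linearly independent.
\item If $\charac k=0$ and the $x_i$ are general, then $X_R\to R$ has monodromy group $S_d$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $A$ be a binary form whose roots are the first $\lfloor d/2\rfloor$ of the $x_i$, and let $B$ be one whose roots are the others. Choose general binary forms $\ell$ and $\ell'$ of degrees $d-2\deg A$ and $d-2\deg B$. These degrees are $(1,1)$ or $(0,2)$. Set $\lambda=0$ if $\charac k\neq2$, and let $\lambda$ be a general linear form if $\charac k=2$. Consider the curve $C\subset\P^1_z\times\P^1_x$ of bidegree $(2,d)$ given by
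\[ \ell A^2z_0^2+\lambda AB\,z_0z_1+\ell'B^2z_1^2=0 .\]
For $\lambda=0$ it is integral, because $\ell A^2$ and $\ell'B^2$ are coprime and their ratio is not a square. Hence it is also integral for general $\lambda$. It has nodes at the $r$ points where $A=z_1=0$ or $B=z_0=0$. Its arithmetic genus is $r$, so it has no other singularities. The map $C\to\P^1_z$ is finite, and it is generically \'etale because its fiber over $z_0=0$ has a reduced point.

Choose a map $\psi\colon R\to\P^1_z$ of degree $a$ that is \'etale over every point over which $C$ is not. A general translate of any separable map will do. Let $f_R$ be the pullback of the equation of $C$. Then (1) and (2) hold.

For (3), first suppose $\charac k\neq2$. At $p\in\Sigma$ we have $f_{xt}=0$ and $f_{tt}\neq0$, so up to scalars the functionals are $h(p)$ and $h_x(p)$. The nodes lie on the $2a$ fibers over $\psi^{-1}\{0,\infty\}$, with at most $d/2$ on each. The restrictions of $h$ to these fibers can be chosen independently, and a form of degree $d$ can be prescribed to first order at $\lfloor d/2\rfloor$ points. This proves (3) in this case. If $\charac k=2$, then $f_{tt}=0$ and $f_{xt}(p)\neq0$, so the functionals are $h(p)$ and $h_t(p)$. Now the restrictions of $h$ to the $r$ lines can be chosen independently, and a form of degree $2a$ can be prescribed to first order at $a$ points.

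For (4), note that $X_R\to R$ is the pullback along $\psi^2$ of the degree $d$ map
\[F=-\ell A^2/(\ell'B^2)\colon\P^1\to\P^1.\]
Up to automorphisms of the source, these maps depend on $d-1$ parameters. Their ramification away from $F^{-1}\{0,\infty\}$ has total degree $d-1$. Only finitely many covers of degree $d$ have a given branch locus, so a general $F$ has $d-1$ branch points besides $0$ and $\infty$, all of them simple.

Suppose $F=F_1\circ F_2$ with both degrees at least two. A branch point of $F_1$ is not a simple branch point of $F$. So $F_1$ is branched only at $0$ and $\infty$, and is totally ramified there. This is impossible, as $F$ has a simple pole. The monodromy group of $F$ is thus primitive and contains a transposition, so it is $S_d$.

Let $\Omega$ be the function field of the Galois closure of $F$. The monodromy group of $X_R\to R$ is the subgroup of $S_d$ fixing $\Omega\cap k(R)$. By the choice of $\psi$, this subfield is unramified over the branch points of $F$ other than $0$ and $\infty$. So the subgroup contains all inertia groups over those points, that is, all transpositions.
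\end{proof}

\subsection{Nodes in a prescribed divisor class}
Let $\Gamma$ be as in Proposition~\ref{prop:spectral}. Fix a line bundle $L_Y$ on $Y$ of degree $16c+3\delta$, and a trivialization of its fiber at $y_0$.

\begin{proposition}\label{prop:body}
Let $M'$ be a line bundle on $\Gamma$ of degree $2cr_s$ on each $\Gamma_s$, and let $q$ be a binary form of degree $d$ with distinct roots. There are a reduced divisor $Z'$ in the smooth locus of $\Gamma\setminus\pi^{-1}(y_0)$ and a section $f_Y$ of $L_Y\boxtimes\O(d)$ with the following properties.
\begin{enumerate}
\item $\O_\Gamma(Z')\cong M'$ and $H^1(\Gamma,M')=0$.
\item The restriction of a section of $L_Y\boxtimes\O(d)$ to $\pi^{-1}(y_0)$ and its $1$-jets at the points of $Z'$ can be prescribed independently.
\item $f_Y$ restricts to $q$ over $y_0$, and $\{f_Y=0\}$ is a nodal curve, finite over $Y$, whose set of nodes is $Z'$.
\end{enumerate}
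\end{proposition}

The class $M'$ may be special. We get around this by writing it as a sum of two general classes and multiplying equations.

\begin{proof}
If $g=0$, take $Z'=\varnothing$ and $f_Y=q$. Suppose $g\geq1$.

Let $\mathcal D$ be the irreducible variety of reduced divisors in the smooth locus of $\Gamma\setminus\pi^{-1}(y_0)$ with $cr_s$ points on each $\Gamma_s$. Fix a line bundle $J$ on $Y$ of degree $8c+2g$. We claim that for general $Z\in\mathcal D$ and $e\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$, the evaluation map
\begin{equation}\label{eq:eval}
H^0\big(S,J(-y_0)\boxtimes\O(e)\big)\to H^0(\O_S/I_Z^2)
\end{equation}
is surjective.

The condition is open, so one example suffices. Make a list of $r$ labels in which $s$ occurs $r_s$ times, and divide it into four parts of size at most $\lceil r/4\rceil$. Take $4c$ general fibers of $\pi$ and assign each part to $c$ of them. On each fiber, choose distinct points of $\Gamma$ on the components named by its part. This gives a divisor $Z\in\mathcal D$. Since $\deg J-1-8c=2g-1$, sections of $J(-y_0)\boxtimes\O(e)$ can be prescribed on the first order neighborhoods of these fibers. Since $2\lceil r/4\rceil\leq e+1$, the double points on each fiber impose independent conditions. The claim follows.

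Let $\mathcal D^\circ\subset\mathcal D$ be the dense open set of divisors that satisfy the claim and whose points lie in distinct fibers. We have
\[\deg\omega_\Gamma|_{\Gamma_s}=r_s(2g-2+2\delta(r-1))\leq cr_s-2 .\]
By duality, a line bundle of degree at least $cr_s$ on every $\Gamma_s$ has no $H^1$, and has no base point in the smooth locus of $\Gamma$. In particular, the Abel map $\mathcal D\to\Pic\Gamma$ is smooth. So the image $U$ of $\mathcal D^\circ$ is a dense open subset of a component of $\Pic\Gamma$. The set $M'\otimes U^{-1}$ is open in the same component and must meet $U$. We obtain $Z_1,Z_2\in\mathcal D^\circ$ with $\O_\Gamma(Z_1+Z_2)\cong M'$. After moving $Z_2$ in its linear system, we may assume that $\pi(Z_1)$ and $\pi(Z_2)$ are disjoint. Then $Z'=Z_1+Z_2$ satisfies (1).

Set $K=\pi_*(I_{Z'}^2\otimes\O(d))$, so that we have an exact sequence
\[0\to K\to H^0(\P^1,\O(d))\otimes\O_Y\to\pi_*(\O_S/I_{Z'}^2)\to0 .\]
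By \eqref{eq:eval}, the sections of $I_{Z_i}^2\otimes(J\boxtimes\O(e))$ restrict to all binary forms of degree $e$ over $y_0$. Multiply those for $Z_1$ and $e=\lfloor d/2\rfloor$ by those for $Z_2$ and $e=\lceil d/2\rceil$. The products generate $K\otimes J^2$ at $y_0$, so $\mumin(K\otimes J^2)\geq0$. Hence $\mumin(K\otimes L_Y)\geq2g+3$. It follows that
\[H^1(K\otimes L_Y(-y_0))=0\quad\text{and}\quad H^1(K\otimes L_Y(-y_0-2y))=0\quad\text{for all }y\in Y.\]
The first vanishing gives (2).

Let $f_Y$ be general in the affine space of sections of $K\otimes L_Y$ that restrict to $q$ over $y_0$. For $y\neq y_0$, this space maps onto $K/\mathfrak m_y^2K$, by the second vanishing. If $y\notin\pi(Z')$, then near $y$ the sheaf $K$ consists of all forms of degree $d$. If $p\in Z'$ lies over $y$, then in coordinates $(t,x)$ centered at $p$, the sheaf $K$ has the basis $t^2,tx,x^2,x^3,\dots,x^d$. As $d\geq3$, our sections therefore realize all $1$-jets at every point outside $Z'\cup\pi^{-1}(y_0)$, and all quadratic terms at each point of $Z'$. Moreover, vanishing on the fiber over $y$ imposes at least $d-1\geq2$ conditions. Over $y_0$, the curve is smooth because $q$ has distinct roots. A dimension count now gives (3).
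\end{proof}

\subsection{Gluing and smoothing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Gamma$, $Q$, and $x_1,\dots,x_r$ from Proposition~\ref{prop:spectral}.

\smallskip\noindent\emph{Step 1: The number of nodes.}
Set
\[ b=\deg L_Y-2c=28\delta r+3\delta,\qquad a=\lfloor\mumin\rfloor-b-\delta r,\qquad L=L_Y(2ay_0),\]
and $M=(L\boxtimes\O(r-1))|_\Gamma\otimes Q^{-1}$. The degree of $M$ on $\Gamma_s$ is $r_s(2c+w_s)$, where $w_s=2a+b-\nu_s$. The bounds on $\nu_s$ give
\[ 2\lfloor\mumin\rfloor-\mumax-b-3\delta r\ \leq\ w_s\ \leq\ a .\]
We claim that the left side is non-negative and that $a\geq1$. For $g=0$, these are exactly the hypotheses. For $g\geq1$, we have $\delta\leq3g$, so
\[ b+3\delta r+2\leq93gr+11g<100dg\leq2\mumin-\mumax\leq\mumin,\]
and both assertions follow.

Exactly $r_s$ of the points $(y_0,x_i)$ lie on $\Gamma_s$, and $r_sw_s$ is an integer between $0$ and $r_sa$. We can therefore choose integers $0\leq m_i\leq a$ such that
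\[ M'=M\Big(-\sum_i m_i\cdot(y_0,x_i)\Big)\]
has degree $2cr_s$ on every $\Gamma_s$.

\smallskip\noindent\emph{Step 2: The special fiber.}
Let $\mathcal Y$ be the blow-up of $Y\times\A^1$ at $(y_0,0)$, with exceptional curve $R$. Its fiber over $0\in\A^1$ is the nodal curve $Y\cup R$. Let $\mathcal L$ be the pullback of $L$, twisted by $\O(-2aR)$. It restricts to $L$ on the nonzero fibers, to $L_Y$ on the component $Y$, and to $\O(2a)$ on $R$. It has no $H^1$ on any fiber. Hence the spaces
\[\Lambda_\epsilon=H^0(\mathcal Y_\epsilon\times\P^1,\mathcal L\boxtimes\O(d))\]
form a vector bundle $\epsilon\colon\Lambda\to\A^1$.

Take $f_R$ from Proposition~\ref{prop:tail}. Choose the coordinate on $R$ so that the restriction $q$ of $f_R$ to the fiber over the point $Y\cap R$ has distinct roots. Apply Proposition~\ref{prop:body} to $M'$ and $q$ to get $Z'$ and $f_Y$. Then $f_0=(f_Y,f_R)$ is a point of $\Lambda_0$. Let $Z''\subset\Sigma$ consist of $m_i$ of the nodes on the line $R\times\{x_i\}$, for each $i$.

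\smallskip\noindent\emph{Step 3: Coordinates on the space of deformations.}
Let $\mathcal G\subset\mathcal Y\times\P^1$ be the preimage of $\Gamma$. Its special fiber is the union of $\Gamma$ and the lines $R\times\{x_i\}$. At each $p\in\Sigma\cup Z'$, both $\mathcal Y\times\P^1$ and $\mathcal G$ are smooth over $\A^1$; for $p\in\Sigma$, this uses that $\Gamma$ is \'etale over $y_0$. Near $p$, trivialize the line bundle and choose relative \'etale coordinates $(\xi,\tau)$ with $\mathcal G=\{\xi=0\}$.

The Hessian of $f_0$ at $p$ is invertible, so the equations $f_\xi=f_\tau=0$ define a scheme that is \'etale over $\Lambda$ at $(f_0,p)$. After replacing $\Lambda$ by an \'etale neighborhood of $f_0$, we obtain a critical point $p(f)$ depending regularly on $f$, with $p(f_0)=p$. Let $\kappa_p$, $\xi_p$, and $\tau_p$ be the values of $f$, $\xi$, and $\tau$ at $p(f)$. Their derivatives at $f_0$ in a direction $h\in\Lambda_0$ are
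\[ d\kappa_p(h)=h(p),\qquad
\begin{pmatrix}d\xi_p(h)\\ d\tau_p(h)\end{pmatrix}
=-\operatorname{Hess}_p(f_0)^{-1}\begin{pmatrix}h_\xi(p)\\ h_\tau(p)\end{pmatrix}.\]
For $p\in\Sigma$, the functionals $d\kappa_p$ and $d\xi_p$ have the same span as the two in Proposition~\ref{prop:tail}(3). For $p\in Z'$, the three functionals amount to the $1$-jet of $h$ at $p$. We can prescribe all these values at once: first choose $h$ over $R$ by Proposition~\ref{prop:tail}(3), and then extend it over $Y$ by Proposition~\ref{prop:body}(2). Thus the functions
\begin{equation}\label{eq:coords}
\epsilon,\qquad \kappa_p,\ \xi_p\quad(p\in\Sigma),\qquad\kappa_p,\ \xi_p,\ \tau_p\quad(p\in Z')
\end{equation}
have independent differentials at $f_0$.

\smallskip\noindent\emph{Step 4: Fixing the class of the nodes.}
Let $T\subset\Lambda$ be defined by $\kappa_p=\xi_p=0$ for $p\in Z'\cup Z''$. After shrinking $\Lambda$, it is smooth over $\A^1$. For $f\in T$ and $p\in Z'\cup Z''$, the point $p(f)$ lies on $\mathcal G$ and maps to a smooth point of $\Gamma$. Let $Z(f)$ be the divisor on $\Gamma$ formed by these images. Then
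\[Z(f_0)=Z'+\sum m_i\cdot(y_0,x_i),\]
which has class $M$. We claim that the map
\[ \Psi\colon T\to\A^1\times\Pic\Gamma\times\A^{\Sigma\setminus Z''},\qquad
f\mapsto\big(\epsilon,\ \O_\Gamma(Z(f)),\ (\kappa_p)_{p\in\Sigma\setminus Z''}\big)\]
is smooth at $f_0$.

It suffices to check this on the fiber $\epsilon=0$. There the points $p(f)$ with $p\in Z''$ move along the lines $R\times\{x_i\}$, which are contracted in $\Gamma$. So $Z(f)$ depends only on the points $p(f)$ with $p\in Z'$, whose coordinates on $\Gamma$ are the $\tau_p$. The derivative of its class with respect to these coordinates is the connecting map
\[H^0(\O_{Z'}(Z'))\to H^1(\O_\Gamma),\]
which is surjective because $H^1(M')=0$. The claim now follows from the independence of \eqref{eq:coords}.

\smallskip\noindent\emph{Step 5: The general fiber.}
Let $f$ be a general point of the component through $f_0$ of the locus in $T$ where $\O_\Gamma(Z(f))\cong M$. Since $\Psi$ is smooth, we have $\epsilon\neq0$, and $\kappa_p\neq0$ for all $p\in\Sigma\setminus Z''$. So $X'=\{f=0\}$ is a member of $|L\boxtimes\O(d)|$ on $S$.

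The curve $\{f_0=0\}$ is finite over $Y\cup R$ and is \'etale over a neighborhood of $Y\cap R$. Away from the fiber over $Y\cap R$, it is smooth except at $\Sigma\cup Z'$. By properness, $X'$ is finite and generically \'etale over $Y$, and its singular points are among the $p(f)$. Such a point lies on $X'$ exactly when $\kappa_p=0$, and then it is a node. Hence $X'$ is nodal, and its set of nodes is $Z(f)$.

Let $\phi\colon X\to Y$ be the normalization of $X'$. Proposition~\ref{prop:nodal} gives $E_\phi\cong\pi_*Q\cong E$. Since $\mumin>0$, we have $H^0(E^\vee)=0$, so $X$ is connected. Since $\mumin>2g-2$, we have $H^1(E)=0$, so the sequence $0\to\O_Y\to\phi_*\O_X\to E^\vee\to0$ splits.

Finally, our family of covers is \'etale over the generic point of $R$, which is a reduced component of the special fiber. So the monodromy group of $X_R\to R$ embeds in that of the general fiber. In characteristic zero, the latter is therefore $S_d$, by Proposition~\ref{prop:tail}(4).
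\end{proof}

\subsection{Sharpness}
The two obstructions below are known. The first is of the type used in \cite{VV}, and the second is the comparison of dimensions mentioned in \cite[\S1.1.3]{DP}.

\begin{proposition}\label{prop:sharp}
The following are not Tschirnhausen bundles of smooth connected covers of $Y$.
\begin{enumerate}
\item $L_1^{\oplus(d-2)}\oplus L_2$, where $L_1$ and $L_2$ are line bundles with $\deg L_2>2\deg L_1$.
\item A general stable bundle of rank $r$ and given slope at most $r(g-1)/2$, if $g\geq2$ and $\charac k=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), suppose there were such a cover, and let $F$ be the kernel of $\phi_*\O_X\to L_2^{-1}$. The multiplication map $F\otimes F\to L_2^{-1}$ factors through $(F/\O_Y)^{\otimes2}$, which is a sum of copies of $L_1^{-2}$. It vanishes for reasons of degree. So $F$ is a subalgebra, and $k(X)$ has a subfield of degree $d-1$ over $k(Y)$. But $d-1$ does not divide $d$.

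In (2), the branch divisor has degree $2\deg E\leq r^2(g-1)$, and this bounds the dimension of the Hurwitz space. The moduli space of stable bundles has the larger dimension $r^2(g-1)+1$.
\end{proof}

\section{Higher dimensions}\label{sec:higher}

In this section $\charac k=0$ and $n=d-2$. We prove Theorem~\ref{thm:higher} by constructing a family of rational normal curves in $\P E$ from a pencil of matrices, and taking a divisor of relative degree $d$ in it. When $\dim Y$ is large, the relevant linear system has base points, and the main task is to control them.

Call an ideal $\mathfrak c$ on a smooth variety $V$ \emph{klt} if its multiplier ideal is trivial. Equivalently, the log discrepancy $A_V(F)$ exceeds $\ord_F\mathfrak c$ for every prime divisor $F$ over $V$.

\subsection{The universal pencil}
Let $\mathbb M$ be the space of pairs $(M_0,M_1)$ of matrices with rows $1,\dots,n$ and columns $0,\dots,n$. Set
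\[ \mathbb W=\{(M,v,x)\in\mathbb M\times\P^n\times\P^1:(x_0M_0+x_1M_1)v=0\}.\]
This is a homogeneous vector bundle over $\P^n\times\P^1$.

\begin{lemma}\label{lem:klt}
The base ideal of the line bundle $\O(1,1-n)$ on $\mathbb W$ is klt.
\end{lemma}
\begin{proof}
We first construct sections. Let $u(x)=(x_0^n,x_0^{n-1}x_1,\dots,x_1^n)^T$. Write the vector of signed maximal minors of $x_0M_0+x_1M_1$ as $Cu(x)$, where $C$ is a square matrix of functions on $\mathbb M$. On $\mathbb W$ this vector is proportional to $v$, so $Cu(x)=ev$ for a section $e$ of $\O(-1,n)$. Then
\[(\det C)\,u(x)=e\cdot\operatorname{adj}(C)v.\]
As $u(x)$ vanishes nowhere, $\sigma=(\det C)/e$ is a regular section of $\O(1,-n)$.

For a constant matrix $P$, the direction $(-x_1P,x_0P)$ is tangent to the fibers of $\mathbb W\to\P^n\times\P^1$. Differentiating $\sigma$ in this direction gives a section of $\O(1,1-n)$. It suffices to show that the ideal $\mathfrak c$ generated by these sections is klt.

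The construction is equivariant for $\GL_{n+1}\times\GL_2$. So we may restrict to the fiber $V$ over $v=[1:0:\dots:0]$ and $x=[1:0]$. It consists of the pairs in which column $0$ of $M_0$ vanishes. On $V$, the ideal $\mathfrak c$ is generated by the partial derivatives of $\sigma$ with respect to the entries of $M_1$. The group $G=\GL_n\times\GL_n$ acts on the rows and on the columns $1,\dots,n$. It rescales $\sigma$ and preserves $\mathfrak c$.

We now use the Hessenberg--triangular form of a pencil, familiar from numerical linear algebra. Let $V_0\subset V$ be defined by $(M_0)_{ij}=0$ for $i>j$ and $(M_1)_{ij}=0$ for $i>j+1$. It is stable under the upper triangular subgroup $B\subset G$, so we have a proper map from a smooth variety
\[\rho\colon\widetilde V=G\times^BV_0\to V.\]
This map is birational. Indeed, write a general point of $V$ as $M_0=(0\,|\,P_0)$ and $M_1=(w\,|\,P_1)$. The flag in the target is necessarily spanned by $w,(P_1P_0^{-1})w,(P_1P_0^{-1})^2w,\dots$, and the flag in the source is its preimage under $P_0$.

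On $V_0$, set $p_i=(M_0)_{ii}$ for $1\leq i\leq n$ and $q_j=(M_1)_{j+1,j}$ for $0\leq j<n$. The minor that omits column $j$ equals
\[ \pm\, q_0\cdots q_{j-1}\,p_{j+1}\cdots p_n\,x_0^{n-j}x_1^j \pmod{x_1^{j+1}}.\]
Thus $C$ is triangular and $e=\pm p_1\cdots p_n$, so that
\[ \sigma|_{V_0}=\pm\prod_j q_j^{\,n-j}\prod_i p_i^{\,i-1}.\]

The Jacobian of $\rho$ along $V_0$ is the determinant of
\[(\beta,\alpha)\mapsto(\beta M_0-M_0\alpha,\ \beta M_1-M_1\alpha)\bmod V_0,\]
where $\beta$ and $\alpha$ are strictly lower triangular and $\alpha$ is extended by zero to the index $0$. Order the unknowns as column $1$ of $\beta$, column $1$ of $\alpha$, column $2$ of $\beta$, and so on. Order the outputs as column $0$ of $M_1$, column $1$ of $M_0$, column $1$ of $M_1$, and so on. The map is then block triangular. Column $j$ of $M_1$ contributes $q_j^{n-1-j}$, and column $j$ of $M_0$ contributes $\pm p_{j+1}\cdots p_n$. So the Jacobian is $\pm\sigma/(q_0\cdots q_{n-1})$.

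By equivariance, the $q_j$ define a simple normal crossing divisor on $\widetilde V$, and the formulas above hold on $\widetilde V$ up to units. Differentiating with respect to $q_j$ shows that $\mathfrak c\cdot\O_{\widetilde V}$ contains $\sigma/q_j$ for every $j$. Therefore, for every prime divisor $F$ over $\widetilde V$,
\[ A_V(F)-\ord_F\mathfrak c\ \geq\ \Big(A_{\widetilde V}(F)-\sum_j\ord_Fq_j\Big)+\max_j\ord_Fq_j .\]
The term in parentheses is non-negative, since simple normal crossing pairs are log canonical. It is positive if all the $\ord_Fq_j$ vanish, and otherwise the last term is positive.
\end{proof}

\subsection{Covers with rational singularities}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
After twisting by a power of $L$, we may assume that $\O_{\P E}(1)$ is very ample. Let $W\subset\P E\times\P^1$ be the smooth complete intersection of $n$ general members of $|\O(1,1)|$, with projection $\pi\colon W\to Y$. Set
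\[N=\O_W(2,2-n)\otimes\pi^*(L^m\otimes\det E^{-1}).\]
For large $m$, the sheaf $\pi_*N$ is globally generated. The base ideal $\mathfrak b$ of $|N|$ is then the base ideal of $\O_W(2,2-n)$ relative to $Y$, which does not depend on $m$.

We claim that $\mathfrak b$ is klt. The equations of $W$ form a general point of $\Theta=H^0(Y,E)^{2n}$. Cover $Y$ by finitely many open sets $U$ on which $E$ is trivial. As $E$ is globally generated, the evaluation map $\Theta\times U\to\mathbb M$ is smooth. The family of all $W$ over $\Theta\times U$ is the pullback of $\mathbb W$. The ideal of Lemma~\ref{lem:klt} stays klt under smooth pullback, and also under restriction to a general fiber over $\Theta$, by generic smoothness applied to a log resolution (see \cite[\S9.5]{Laz}). The resulting ideal is contained in $\mathfrak b$, because $\O(2,2-n)=\O(1,1-n)\otimes\O(1,1)$ and $\O(1,1)$ has no base points. This proves the claim.

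Let $X'\in|N|$ be general. Take a log resolution $\widetilde W\to W$ of $\mathfrak b$, with $\mathfrak b\cdot\O_{\widetilde W}=\O(-F)$. The divisor $K_{\widetilde W/W}-F$ is effective, since $\mathfrak b$ is klt. By Bertini's theorem, the pullback of $X'$ is $F$ plus a smooth divisor transverse to the exceptional locus. Hence the pair $(W,X')$ is purely log terminal. It follows that $X'$ is normal and log terminal, and so has rational singularities \cite[5.50, 5.51, and 5.22]{KM}.

We compute direct images from the Koszul complex of $W$, whose terms are sums of copies of $\O(-j,-j)$ with $0\leq j\leq n$. The fibers of $\P E$ have dimension $n$, so $R\pi_*\O_W=\O_Y$. After twisting by $\O(-2,n-2)$, the terms with $j\leq n-2$ have no cohomology along $\P^n$, and the term with $j=n-1$ has none along $\P^1$. The last term is $\O(-n-2,-2)$, whose only direct image is $E^\vee\otimes\det E^{-1}$, in degree $n+1$. Thus
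\[R\pi_*\O_W(-X')=(E\otimes L^m)^\vee[-1].\]
We conclude that $R^i\pi_*\O_{X'}=0$ for $i>0$, and that there is an exact sequence
\[0\to\O_Y\to\pi_*\O_{X'}\to(E\otimes L^m)^\vee\to0 .\]
For large $m$ we have $H^1(E\otimes L^m)=0$, so the sequence splits. We also have $H^0((E\otimes L^m)^\vee)=0$, so $X'$ is connected, and hence irreducible.

Set $X=\Spec_Y\pi_*\O_{X'}$. It is finite and flat over $Y$, with the required direct image. Since $\dim X'=\dim Y$, the Stein factorization map $\gamma\colon X'\to X$ is birational, and $X$ is normal. Since $X\to Y$ is finite, the vanishing of $R^i\pi_*\O_{X'}$ for $i>0$ gives $R\gamma_*\O_{X'}=\O_X$. As $X'$ has rational singularities, so does $X$.
\end{proof}

\end{document}
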